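# Discrete uniformization converges on arbitrary meshes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that discrete uniformization by vertex scaling converges to classical uniformization, with no assumption on the angles, valences or relative sizes of the triangles. In particular, it converges for every sequence of geodesic triangulations of a closed Riemannian surface whose mesh tends to zero. We also prove the conjecture of Luo, Luo, Rao and Zhao that discrete Riemann mappings of arbitrary nets converge to the Riemann mapping $f$. Their conformal factors converge to $|f'|$. The main tool is a stability inequality for discrete conformal maps with an absolute constant.

## 1. Introduction

### Definitions

A *polyhedral surface* $P$ is glued from Euclidean triangles that form a locally finite Delaunay triangulation, as in [LLRZ]. Every closed Euclidean cone surface has such a triangulation [BS]. Write $V$ for the vertex set and $\theta(v)$ for the cone angle at $v$. On a triangle $T$ with circumcenter $z_T$ and circumradius $R_T$, put

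$$t=\sqrt{R_T^2-|z-z_T|^2},\qquad ds^2=\frac{|dz|^2+dt^2}{t^2}. \tag{1}$$

This defines a hyperbolic metric on $P\setminus V$ with cusps at $V$. A *discrete conformal map* is a vertex-preserving homeomorphism that is an isometry of these metrics. On closed surfaces this is vertex scaling with Delaunay flips [BPS, GLSW].

For a closed set $Y\subset\hat{\mathbb C}$ with at least three points, the *dome* $\partial C(Y)$ is the boundary of its hyperbolic convex hull, doubled if the hull is planar. By Thurston's theorem it is a complete hyperbolic surface.

Suppose $P$ has bounded circumradii. The discrete uniformization theorem [LLRZ, Theorem 1.1] gives an isometry from the punctured universal cover of $P$ onto a dome $\partial C(W\cup(\hat{\mathbb C}\setminus\mathbb K))$. Here the *model* $\mathbb K$ is $\hat{\mathbb C}$, $\mathbb C$ or $\mathbb D$, and $W$ is closed and discrete in $\mathbb K$. The induced bijection $\tilde V\to W$ is the *discrete uniformization map*. It is unique up to conformal and anticonformal automorphisms of $\mathbb K$, and the deck group acts by such automorphisms.

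### Previous results

The basic question is whether this construction approximates classical uniformization. The known results all require uniformly nondegenerate triangles.

- Bücking [Bü] treats acute triangular lattices. Gu, Luo and Wu [GLW] treat uniformly acute triangulations of disks and tori.
- Wu and Zhu [WZ], and Luo, Wu and Zhu [LWZ], treat closed surfaces and give error bounds. They assume that all angles are bounded below and that the Delaunay condition is uniformly strict.
- Glickenstein and Sidbury [GS] assume uniform nondegeneracy and a local rigidity condition.
- For Jordan domains, Luo, Sun and Wu [LSW] treat suitably chosen equilateral approximations. Lin and Liu [LL] treat all equilateral approximations, with convergence up to the boundary.

Convergence for arbitrary nets in a simply connected domain is Conjecture 1.7 of [LLRZ]. For circle packings, the corresponding passage from regular to arbitrary combinatorics is due to He and Schramm [HS].

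### Results

Let $\Omega\subsetneq\mathbb C$ be simply connected and let $V\subset\Omega$ be closed and discrete. A *discrete Riemann mapping* $V\to W\subset\mathbb D$ is the bijection of cusps induced by an orientation-preserving isometry
$$\partial C(V\cup\Omega^c)\to\partial C(W\cup\mathbb D^c);$$
see [LLRZ, Theorem 1.6]. Its *conformal factor* $e^{u(v)}$ is the limit, at the cusp $v$, of the ratio of target height to source height in upper half-space. An edge $vv'$ common to both domes has its Euclidean length multiplied by $e^{(u(v)+u(v'))/2}$.

**Theorem A.** *Let $f:\Omega\to\mathbb D$ be a Riemann mapping with $f(p)=0$. Let $f_n:V_n\to\mathbb D$ be discrete Riemann mappings with $p\in V_n$ and $f_n(p)=0$. Suppose every nonempty open subset of $\Omega$ meets $V_n$ for all large $n$. Then there are $\alpha_n\in\mathbb R$ such that, for every compact $K\subset\Omega$,*
$$\sup_{V_n\cap K}|e^{i\alpha_n}f_n-f|\to0,\qquad \sup_{V_n\cap K}\big|e^{u_n}-|f'|\big|\to0 .$$

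The first limit proves Conjecture 1.7 of [LLRZ].

**Theorem B.** *Let $(M,g)$ be a connected oriented smooth Riemannian surface. There is a function $\epsilon_*:M\to(0,1]$, locally bounded away from zero, with the following property. Let $P_n=(M,V_n,g_n)$ be polyhedral surfaces, and let $R_n(x)$ be the largest circumradius of a Delaunay triangle containing $x$. Assume:*

- **(H1)** *The identity $(M,g)\to(M,g_n)$ is $\lambda$-bi-Lipschitz for a fixed $\lambda$. The Beltrami coefficients of $g_n$ converge locally in measure to that of a conformal structure $\mathfrak c$.*
- **(H2)** *For each compact $K$, the numbers $\varepsilon_n=\sup_KR_n$ satisfy $\varepsilon_n\to0$ and $\varepsilon_n^2\sum_{v\in V_n\cap K}|2\pi-\theta_n(v)|\to0$.*
- **(H3)** *$R_n\le\epsilon_*$ for large $n$. (For closed $M$ this follows from (H2).)*

*Let $f:\tilde M\to\mathbb K$ uniformize $(M,\mathfrak c)$. Then $P_n$ has model $\mathbb K$ for large $n$, and its suitably normalized discrete uniformization maps converge to $f$ locally uniformly. Hence the uniformizing representations of $\pi_1M$ converge. If $M$ is closed, the uniformized surfaces converge to $(M,\mathfrak c)$ in Teichmüller space.*

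**Corollary.** *Let $M$ be closed and oriented. Discrete uniformization converges to classical uniformization in each of the following cases.*

1. *$P_n$ is obtained from any geodesic triangulation of $(M,g)$ by replacing each triangle with the Euclidean triangle having the same side lengths, and the largest diameter of a triangle tends to $0$.*
2. *$P_n$ is a fixed Euclidean cone surface, with any vertex sets that contain the cone points and become dense.*
3. *$g_n$ is $(1+o(1))$-bi-Lipschitz to $g$, $\varepsilon_n=\max R_n\to0$, and $|V_n|=O(\varepsilon_n^{-2})$.*

Both theorems come from a local form of the following inequality.

**Theorem C.** *Let $\Phi:P_0\to P_1$ be an orientation-preserving discrete conformal map between closed oriented polyhedral surfaces of area $1$. Let $\varepsilon$ be the largest Delaunay circumradius of $P_0$, and let $\kappa=\sum_v|\theta_0(v)-\theta_1(\Phi(v))|$. Then, with an absolute constant $C$,*
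$$\int_{P_0}|\bar\partial\Phi|\le C(\varepsilon^2\kappa)^{1/120}.$$

An example in §7 shows that $\varepsilon^2\kappa$ is the right parameter. The exponent is not optimized. Theorems A and B give neither rates nor boundary convergence, so they do not contain those parts of [WZ] and [LL].

The proof starts from the fact that a cone angle equals the hyperbolic area of the Voronoi cell of the corresponding cusp. A discrete conformal change therefore moves area between cells, always from larger conformal factors to smaller ones. This yields an energy estimate that needs no control of the triangulations or their flips.

The Delaunay–Voronoi duality for cusps is classical [EP, GLSW]. A related angle formula and comparison principle are used for lattices in [LL]. The viewpoint of prescribed cell areas is borrowed from semi-discrete optimal transport. The compactness arguments adapt the length–area method of Courant, Lebesgue and Wolff.

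## 2. Heights and Voronoi cells

Let $\Sigma$ be a connected, complete, oriented hyperbolic surface, and let $S$ be obtained by filling in some of its cusps. The symbols $\nabla$, $\Delta$ and $dA$ refer to the hyperbolic metric. In §§2–3, constants $C$ are absolute.

A *height* is a function $t:\Sigma\to(0,\infty)$ with $\log t$ 1-Lipschitz. Let $d_t$ be the path distance of $t\,ds$, where paths may end at cusps.

We call $t$ *polyhedral with mesh $\varepsilon$* on an open set $O\subset S$ if:

- $O$ is covered by finitely many ideal triangles with their vertices, called *faces*, which meet edge to edge;
- on each face, $(t,ds^2)$ has the form (1) with $R_T\le\varepsilon$;
- at each edge meeting $O$, the two opposite Euclidean angles have sum at most $\pi$.

Put $V=O\setminus\Sigma$. The *flat metric* of $t$ is $t^2ds^2-dt^2$, and $\theta(v)$ denotes its cone angle at $v\in V$. A point of $O$ is *deep* if its $d_t$-distance from $S\setminus O$ exceeds $10\varepsilon$. Faces have $d_t$-diameter at most $\pi\varepsilon$, and $t\le\varepsilon$ on $O$.

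We use the hyperboloid model of the universal cover $\mathbb H^2$, with the sign convention $x\cdot y=\cosh d(x,y)$. For a lifted face $T$, let $c_T\in\mathbb H^2$ correspond to the top of its hemisphere. This point need not lie in $T$. On $T$,

$$\frac1t=\frac{x\cdot c_T}{R_T},\qquad \nu:=\frac t{R_T}=\sqrt{1-|\nabla\log t|^2},\qquad dA_{\rm flat}=t^2\nu\,dA. \tag{2}$$

Consider an edge of $T$ with opposite angle $\alpha$. At distance $s$ from its highest point, the outward normal derivative of $\log t$ is $-\cos\alpha/\cosh s$. The Delaunay condition $\cos\alpha+\cos\alpha'\ge0$ therefore says that *the normal derivative of $\log t$ has a nonnegative jump across each edge*.

Represent each lift of a vertex in $V$ by the null vector $\xi$ with $\xi\cdot c_T=2R_T$ for the faces $T$ at that lift. This is consistent, because the linear functions in (2) agree on the plane spanned by a common edge. The Busemann function $b_\xi(x)=\log(x\cdot\xi)$ satisfies $|\nabla b_\xi|=1$ and $\Delta b_\xi=1$.

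The ray from $x$ to $\xi$ is $\gamma(s)=e^{-s}x+\sinh(s)\,\xi/(x\cdot\xi)$, and it eventually lies in a face. By (2) and the Lipschitz condition, $e^st(\gamma(s))$ increases to $x\cdot\xi$. So if $\xi$ lifts $v$, then

$$t(x)\le x\cdot\xi,\qquad d_t(x,v)\le x\cdot\xi. \tag{3}$$

The geodesic from $\xi$ to another lift $\xi'$ has a point where both products equal $\sqrt{\xi\cdot\xi'/2}$. Also $\xi/(x\cdot\xi)=x-\nabla b_\xi(x)$. Hence, for every $x$,

$$d_t(v,v')^2\le2\,\xi\cdot\xi'=(x\cdot\xi)(x\cdot\xi')\,|\nabla b_\xi-\nabla b_{\xi'}|^2(x). \tag{4}$$

Put $r(x)=\min_\xi x\cdot\xi$, where $\xi$ runs over all lifts of $V$. The minimum is locally finite, since $V$ is finite and each cusp has an embedded horoball. The *cell* of $\xi$ is the convex set where $\xi$ attains the minimum. It contains the ray to $\xi$ from each of its points. Its image in $\Sigma$ is the cell of $v$.

**Lemma 1.** *If a face $T$ contains a deep point, then $r(c_T)=2R_T$. For $x\in T$,*
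$$2t(x)=\max_{c\in\mathbb H^2}\frac{r(c)}{x\cdot c}, \tag{5}$$
*and the maximum is attained at $c_T$. In particular $t\le r\le2t$ on $T$.*

*Proof.* Suppose $\xi'\cdot c_T<2R_T$ for some lift $\xi'$. Let $Q$ be the convex hull of $T$ and $\xi'$. Write $x\in Q$ as a nonnegative combination $\sum a_j\xi_j$ of its four vertices. Then
$$1\le x\cdot c_T\le2R_T\sum a_j,\qquad 1=\sum a_j\,x\cdot\xi_j.$$
So some $x\cdot\xi_j\le2R_T$. By (4) at $c_T$, the four vertices have mutual $d_t$-distances at most $4R_T$. By (3), $Q$ projects into $O$.

Follow the ray from an interior point $x$ of $T$ to $\xi'$. The function $h=1/t$ satisfies $h''=h$ in faces, and $h'$ has nonpositive jumps at edges. Hence $h(s)\le\gamma(s)\cdot c_T/R_T$ for all $s\ge0$. Multiplying by $e^{-s}$ and letting $s\to\infty$ gives $2R_T\le\xi'\cdot c_T$, a contradiction.

Now write $x\in T$ as $\sum a_j\xi_j$ over the vertices of $T$. Then $1/t(x)=2\sum a_j$, so $x\cdot c\ge r(c)/(2t(x))$, with equality at $c_T$. Taking $c=x$ and using (3) gives the last assertion. ∎

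**Lemma 2.** *The cell of a deep vertex $v$ has hyperbolic area $\theta(v)$, and $r\le2\varepsilon$ on it.*

*Proof.* Put a lift $\xi$ at $\infty$ in the upper half-plane. List its neighbors $\xi_j$ from left to right, and let $c_j=c_{T_j}$ for $T_j=(\xi,\xi_j,\xi_{j+1})$. The set $H_j=\{b_{\xi_j}<b_\xi\}$ is an open half-disk centered at $\xi_j$.

The point $c_j$ lies on $\partial H_j\cap\partial H_{j+1}$, and by Lemma 1 it lies in the cell of $\xi$. The part of $\partial H_j$ outside $H_{j+1}$ lies weakly to the left of $c_j$, so $\operatorname{Re}c_{j-1}\le\operatorname{Re}c_j$. Thus the arcs $[c_{j-1},c_j]\subset\partial H_j$ form a periodic graph over $\mathbb R$. The region above this graph is in the cell by convexity, and the region below is covered by the $H_j$. So the cell is the convex hull of $\xi$ and the $c_j$, and $r\le2\varepsilon$ on it.

At the top of the hemisphere of $T_j$, the two bisectors are tangent to the Euclidean perpendicular bisectors of the two sides at $v$. The exterior angle at $c_j$ is therefore the Euclidean angle of $T_j$ at $v$. These angles add when several $c_j$ coincide. Gauss–Bonnet, applied to the cell modulo the stabilizer of $\xi$, gives area $\theta(v)$. ∎

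The next lemma replaces all assumptions on the shapes of triangles.

**Lemma 3.** *Let $\psi$ be Lipschitz in the flat metric, with compact support in $O$. Let $R$ equal $R_T$ on each face $T$. Then*
$$\int\psi^2t^2\nu^{-1/2}\,dA\le\int\big(10\psi^2+16R^2|d\psi|_{\rm flat}^2\big)\,dA_{\rm flat}.$$

*Proof.* Let $N=t^2\nu^{-1/2}\nabla\log t$. In a face $\nu=1/\cosh d(\cdot,c_T)$, and polar coordinates give
$$\operatorname{div}N=\tfrac12t^2\nu^{-1/2}(1-5\nu^2).$$
The normal component of $N$ has a nonnegative jump across edges, because $a\mapsto a(1-b^2-a^2)^{-1/4}$ is increasing. Since $|N|\le\varepsilon^2$, the cusps contribute no boundary terms. Integrating by parts and using $|\nabla\psi|\le t|d\psi|_{\rm flat}$ gives
$$\tfrac12\int\psi^2t^2\nu^{-1/2}\le\tfrac52\int\psi^2t^2\nu^{3/2}+\tfrac14\int\psi^2t^2\nu^{-1/2}+4\int|d\psi|^2_{\rm flat}\,t^4\nu^{-1/2}.$$
Finally, $t^4\nu^{-1/2}=R^2t^2\nu^{3/2}$ and $\nu\le1$. ∎

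## 3. The stability inequality

Let $t_0,t_1$ be heights on the same surface $\Sigma$, polyhedral on $O$ with meshes $\varepsilon_0,\varepsilon_1$. Their triangulations may be unrelated. Write $d_i$ for $d_{t_i}$ and $dA_i$ for the flat area elements. Put
$$p_i=\nabla\log t_i,\qquad B_i=(I-p_i\otimes p_i)^{1/2},\qquad d\mu=t_0t_1\,dA.$$
The eigenvalues of $B_i$ are $1$ and $\nu_i$.

Let $\Phi$ be the identity map from the first flat metric to the second. In oriented orthonormal frames, $D\Phi=(t_1/t_0)B_1B_0^{-1}$. Since $dA_0=t_0^2\nu_0\,dA$,

$$\|D\Phi\|\,dA_0\le d\mu,\qquad|\bar\partial\Phi|\,dA_0\le\|B_1-B_0\|\,d\mu. \tag{6}$$

**Proposition 4.** *Let $G\subset G'\subset G''\subset O$ be measurable. Suppose that for $i=0,1$ the distances $d_i(G,S\setminus G')$, $d_i(G',S\setminus G'')$ and $d_i(G'',S\setminus O)$ are at least $\varrho\in(0,\infty]$. Put $\kappa=\sum_{V}|\theta_0-\theta_1|$, and let $\Lambda,\sigma>0$ satisfy*
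$$\Lambda\ge\sum_{i=0,1}\int_Ot_i^2\nu_i^{-1/2}\,dA,\qquad\sigma\ge\varepsilon_0^2\big(\kappa/\Lambda+\varrho^{-2}\big).$$
*If $L\ge1$ and $20L\max(\varepsilon_0,\varepsilon_1)\le\varrho$, then*
$$\int_G\|B_1-B_0\|\,d\mu\le C\Lambda\big(e^{-L/4}+e^{3L/8}\sigma^{1/48}\big).$$

*Proof.* Since $\mu(O)\le\Lambda$, we may assume $\sigma\le1$.

Normalize the vectors $\xi$ by $t_0$. The vectors normalized by $t_1$ are $e^{u_\xi}\xi$, where $u_\xi=u(v)$ is the limit of $\log(t_1/t_0)$ along rays to $v$. For $0\le s\le1$, put
$$\beta_s=\min_\xi(b_\xi+su_\xi),\qquad w=\beta_1-\beta_0 .$$
Thus $r_i=e^{\beta_i}$ for $i=0,1$. At almost every $x$ the minimizers $\xi_0(x),\xi_1(x)$ for $s=0,1$ are unique. Let $v_0(x),v_1(x)$ be the corresponding vertices. Then
$$u(v_1)\le w\le u(v_0),\qquad\nabla w=\nabla b_{\xi_1}-\nabla b_{\xi_0}.$$
Put $\delta=u(v_0)-u(v_1)\ge0$ and $\hat\delta=1-e^{-\delta}$. Where $\delta=0$ we have $\xi_0=\xi_1$ and $\nabla w=0$. There we read the quotients below as $0$.

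We use an averaging device. For $q\ge0$ on $\Sigma$, let $q^{[a]}(o)$ be the integral of its lift over a ball of radius $a$ about a lift of $o$. Unfolding gives $\int q_1^{[a]}q_2=\int q_1q_2^{[a]}$. Write $Z^a$ for the hyperbolic $a$-neighborhood of $Z\cap\Sigma$. If $\omega>0$ and $\log\omega$ is 2-Lipschitz, it follows that

$$\int_Zq\,\omega\le C\int_{Z^1}q^{[1]}\omega,\qquad\int_Zq^{[a]}\omega\le Ce^{3a}\int_{Z^a}q\,\omega. \tag{7}$$

**Step 1.** *For every such $\omega$ and every measurable $Z$,*
$$\int_Z\frac{|\nabla w|^2}{\hat\delta}\,\omega\,dA\le C\int_{Z^1}\omega\,dA. \tag{8}$$

Work in $\mathbb H^2$. For almost every $x$, the affine functions $s\mapsto b_\xi(x)+su_\xi$ are distinct. As $s$ increases from $0$ to $1$, the minimizer makes finitely many switches $\xi\to\xi'$, each with $u_\xi>u_{\xi'}$. By Cauchy–Schwarz,
$$\frac{|\nabla w|^2}{\delta}\le\sum_{\text{switches}}\frac{|\nabla b_\xi-\nabla b_{\xi'}|^2}{u_\xi-u_{\xi'}}.$$
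A given switch occurs at time $s(x)=(b_{\xi'}(x)-b_\xi(x))/(u_\xi-u_{\xi'})$. Apply the coarea formula to this function, for each pair $(\xi,\xi')$. For a cutoff function $\Psi\ge0$ we obtain
$$\int\Psi\frac{|\nabla w|^2}{\delta}\,dA\le\int_0^1\!\!\int\Psi\,dj_s\,ds.$$
Here $j_s$ is the measure with length density $|\nabla b_\xi-\nabla b_{\xi'}|$ on the edges of the Voronoi diagram of $\beta_s$. Each edge belongs to only one pair, since three distinct null directions are linearly independent.

As distributions, $\Delta\beta_s=dA-j_s$. Since $|\nabla\beta_s|=1$, we get $\int\Psi\,dj_s\le\int(\Psi+|\nabla\Psi|)\,dA$. Now $1/\hat\delta\le1+1/\delta$ and $|\nabla w|\le2$, so $(|\nabla w|^2/\hat\delta)^{[1]}\le C$. Then (7) gives (8).

**Step 2.** *With $\varphi(a)=1/(1+e^{-a})$,*
$$\int_{G^{L+3}}\hat\delta\,\varphi'(w)\,dA\le C(\kappa+\Lambda\varrho^{-2}). \tag{9}$$

On $V$, put $\psi=\min\{1,(2-2d_0(\cdot,G)/\varrho)_+\}$. It vanishes outside $G'$. Write $\psi_i=\psi(v_i(x))$ and $\varphi_i=\varphi(u(v_i(x)))$.

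Points of $G''$ are deep for both heights. By Lemma 2 and (3), $\psi_0$ and $\psi_1$ vanish outside $G''$. Since $t_0\le\varepsilon_0$ on $O$, we have $(G'')^1\subset O$ and $G^{L+3}\subset G'$. On $G^{L+3}$ we have $d_0(v_0,G)\le(L+5)\varepsilon_0\le\varrho/2$, so $\psi_0=1$ there.

Lemma 2 gives the transport identity
$$\int_\Sigma(\psi_0^2\varphi_0-\psi_1^2\varphi_1)\,dA=\sum_v\psi(v)^2\varphi(u(v))\big(\theta_0(v)-\theta_1(v)\big)\le\kappa.$$
The integrand vanishes where $\delta=0$. Elsewhere, expanding $\psi_1^2$ about $\psi_0$ and applying Young's inequality gives
$$\psi_0^2\varphi_0-\psi_1^2\varphi_1\ge\tfrac12\psi_0^2(\varphi_0-\varphi_1)-2(\psi_0-\psi_1)^2\frac{\varphi_0\varphi_1}{\varphi_0-\varphi_1}.$$
Next,
$$\varphi_0-\varphi_1=\varphi_0\varphi_1e^{-u(v_1)}\hat\delta=\varphi_0(1-\varphi_1)\hat\delta\ge\varphi'(w)\hat\delta.$$
By (4),
$$(\psi_0-\psi_1)^2\le4\varrho^{-2}\,r_0r_1e^{-u(v_1)}|\nabla w|^2.$$
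Combining these with $r_i\le2t_i$ on $G''$ yields
$$\tfrac12\int\psi_0^2\,\hat\delta\,\varphi'(w)\,dA\le\kappa+32\varrho^{-2}\int_{G''}\frac{|\nabla w|^2}{\hat\delta}\,d\mu.$$
Now (8) with $\omega=t_0t_1$ proves (9).

**Step 3.** *We have*
$$\int_{G^{L+3}}|\nabla w|\,d\mu\le C\Lambda\sigma^{1/6}. \tag{10}$$

On this set,
$$\varphi'(w)=\frac{r_0r_1}{(r_0+r_1)^2}\ge\frac{t_0t_1}{4(t_0+t_1)^2}.$$
Let $m=\sigma^{-1/3}\ge1$. By (9), the part where $t_1\le m\varepsilon_0$ contributes at most $Cm^2\Lambda\sigma$ to $\int\hat\delta\,d\mu$. On the remaining part, $t_0t_1\le t_1^2/m$. Hence $\int_{G^{L+3}}\hat\delta\,d\mu\le C\Lambda\sigma^{1/3}$. Cauchy–Schwarz and (8) give (10).

**Step 4: from $w$ to the heights.** Let $G_*=\{x\in G:\nu_0,\nu_1\ge2e^{-L}\}$ and $W=|\nabla w|^{[L+2]}$. We claim that
$$\big(1_{G_*}|p_1-p_0|^2\big)^{[1]}\le CW^{1/2}. \tag{11}$$

Fix $o\in\mathbb H^2$. The left side is bounded, so assume $W(o)\le1$. Let $y\in\bar B(o,L+1)$ and $0<a\le1$. Average over the curves equidistant from the segment $[o,y]$ at distances at most $a$. Since $w$ is 2-Lipschitz, this gives
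$$|w(y)-w(o)|\le4a+W(o)/(2a).$$
Hence $|w(y)-w(o)|\le5W(o)^{1/2}$.

Define
$$\tau_i(x)=\max_{c\in\bar B(o,L+1)}\big(\beta_i(c)-\log(x\cdot c)\big).$$
Then $k=\tau_1-\tau_0-w(o)$ satisfies $|k|\le5W(o)^{1/2}$. Each $\tau_i$ is 1-Lipschitz and satisfies $\Delta\tau_i\ge-2$, so the measure $|\Delta k|$ has mass at most $C$ on $B(o,2)$. Integration by parts against a cutoff gives
$$\int_{B(o,1)}|\nabla k|^2\le CW(o)^{1/2}.$$

Suppose $x\in B(o,1)$ lies over $G_*$ and is interior to a face $T$ of $t_i$. Then $d(x,c_T)\le L$ by (2). By (5), $\tau_i=\log2t_i$ near $x$. So $\nabla k=p_1-p_0$ at almost every point of $B(o,1)$ over $G_*$. This proves (11).

By (7), (10), (11) and Cauchy–Schwarz,
$$\int_{G_*}|p_1-p_0|^2\,d\mu\le C\int_{G^1}W^{1/2}\,d\mu\le C\Lambda e^{3L/2}\sigma^{1/12}.$$
For positive matrices,
$$\|B_1-B_0\|\le\|B_1^2-B_0^2\|^{1/2}\le(2|p_1-p_0|)^{1/2}.$$
By Hölder's inequality, $G_*$ contributes at most $C\Lambda e^{3L/8}\sigma^{1/48}$ to the required integral.

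Finally, the integral of $t_i^2$ over $O\cap\{\nu_i<2e^{-L}\}$ is at most $C\Lambda e^{-L/2}$. So $\mu(G\setminus G_*)\le C\Lambda e^{-L/4}$. ∎

**Proof of Theorem C.** Identify the two hyperbolic surfaces by $\Phi$. Take $G=O=S$ and $\varrho=\infty$. By Lemma 3 we may take $\Lambda=20$. Let $\sigma>\varepsilon^2\kappa$. If $\sigma\le e^{-30}$, choose $e^L=\sigma^{-1/30}$. Then (6) and Proposition 4 give the bound $C\sigma^{1/120}$. Otherwise the same bound follows from $\mu(S)\le20$. Let $\sigma\downarrow\varepsilon^2\kappa$. ∎

## 4. Limits are conformal

For a dome $\Sigma=\partial C(Y)$, put $\hat\Sigma=\Sigma\cup Y$. In the Klein model this is the boundary of the Euclidean convex hull of $Y$, or the double of that hull if it is planar. Let $F$ be the natural map from $\hat\Sigma$ to the closed Klein ball. We use two facts.

**(F1)** *The preimage under $F$ of an open Euclidean half-space is connected.* This is a standard property of convex surfaces.

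**(F2)** *With absolute constants, $\int_\Sigma|\nabla F|^2dA\le C$. In any upper half-space coordinates $(z,t)$, the function $\zeta=\frac12\log(|z|^2+t^2)$ satisfies*
$$\int_{\Sigma\cap\{a<\zeta<b\}}|\nabla\zeta|^2\,dA\le C(b-a)\qquad(b-a\ge1).$$

To prove (F2) we use [LW, Theorem 4.1]: the boundary of a hyperbolically convex set has Euclidean area at most $16\pi$ in the Poincaré ball. The first bound follows because that model is conformal and its map to the Klein ball is 2-Lipschitz. The theorem also bounds the Euclidean area of a dome in $\{0\le\zeta\le1\}$. Rescaling and summing gives the second bound.

**Setting.** Let $(X,g)$ be a connected oriented Riemannian surface. For each $n$, suppose we are given:

- a dome $\Sigma_n=\partial C(Y_n)$, with its map $F_n$;
- a height $t_0$ on $\Sigma_n$, whose dependence on $n$ we suppress;
- an identification of an open set $X_n\subset X$ with an open subset of $\hat\Sigma_n$ that meets $Y_n$ only in isolated points, called vertices.

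Assume that each open $O\Subset X$ lies in $X_n$ for large $n$, and that $t_0$ is then polyhedral on $O$. Assume that the flat metrics $g_n$ of $t_0$ satisfy (H1) and (H2) on compact sets.

The vertices then become dense in $X$. From now on, constants may depend on $\lambda$ and on fixed charts. By (2) and Lemma 3, for functions $\chi$ and compact sets $K$,

$$|d\chi|_g\,dA_g\le C|\nabla\chi|\,t_0\,dA,\qquad\limsup_n\int_Kt_0^2\nu_0^{-1/2}\,dA\le C\operatorname{Area}_g(K). \tag{12}$$

**Proposition 5.** *After applying orientation-preserving isometries of $\mathbb H^3$ and passing to a subsequence, $F_n$ converges locally uniformly to a conformal or anticonformal embedding $f:(X,\mathfrak c)\to S^2$. Moreover,*
$$x\in X,\quad x_n\in\hat\Sigma_n,\quad F_n(x_n)\to f(x)\quad\Longrightarrow\quad x_n\to x\text{ in }X. \tag{13}$$

*Proof.* Choose three sequences of vertices converging to distinct points of $X$. Normalize their images to be three fixed points $y_1,y_2,y_3\in S^2$.

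**Step 1: compactness.** Take a coordinate $z$ centered at $x\in X$. Choose $b$ so small that two normalizing vertices, say those over $y_1$ and $y_2$, lie outside $\{|z|\le b\}$ for large $n$. Fix $a<b/2$. By (12) and (F2), for large $n$,
$$\int_{a<|z|<b}\frac{|dF_n|_g}{|z|}\,dA_g\le C\Big(\int_{a<|z|<b}\frac{t_0^2}{|z|^2}\,dA\Big)^{1/2}\le C\sqrt{\log(b/a)}.$$
So some circle $\gamma=\{|z|=s\}$, with $a<s<b$, has image of length at most $\ell=C/\sqrt{\log(b/a)}$. This image lies in a closed Euclidean ball $B$ of radius $\ell$.

Let $y\in S^2$ be the image of a vertex inside $\gamma$. Both chords $[y,y_1]$ and $[y,y_2]$ meet $B$. Otherwise some open half-space would contain one chord and miss $B$, contradicting (F1). The sine of the angle between the chords is at least $|y_1-y_2|/2$. Hence $B$ lies within distance $C\ell$ of $y$.

The set $\{\langle F_n,y\rangle<1-C\ell\}$ is therefore disjoint from $\gamma$. It is connected, and for small $\ell$ it contains a normalizing vertex outside $\gamma$. So it misses the inside of $\gamma$, and
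$$\operatorname{diam}F_n(\{|z|<a\})\le C\sqrt\ell$$
for large $n$. Since $\ell\to0$ as $a\to0$, a subsequence converges locally uniformly to a continuous map $f$. This map is nonconstant. It takes values in $S^2$ because the vertices become dense.

**Step 2: proof of (13).** Suppose that, along a subsequence, $x_n$ stays outside a coordinate disk $\{|z|\le s_0\}$ about $x$. Use upper half-space coordinates with $f(x)=0$. Choose a disk $D\Subset X$ and a number $b$ such that $\zeta\ge b$ on $D$ for large $n$. Choose $a_n\to-\infty$ such that $\zeta<a_n$ at both $x$ and $x_n$.

Let $\chi_n$ be $(b-\zeta)/(b-a_n)$ truncated to $[0,1]$. By (F2) and (12), $d\chi_n\to0$ in $L^1_{\rm loc}(X)$. Since $\chi_n=0$ on $D$, the Poincaré inequality gives $\chi_n\to0$ in $W^{1,1}_{\rm loc}(X)$.

By (F1), the set $\{\zeta<a_n\}$ is connected, so it meets every circle $\{|z|=s\}$ with $s\le s_0$. On almost every such circle, the mean of $\chi_n$ plus the integral of $|d\chi_n|$ is therefore at least $1$. Integrating over $s_0/2<s<s_0$ gives a contradiction.

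This proves (13). In particular $f$ is injective, and hence open.

**Step 3: the target is locally polyhedral with small mesh.** Take small disks $O\Subset O'\Subset X$, and upper half-space coordinates with $\infty\notin f(\overline{O'})$. Write $F_n=(\Phi_n,t_1)$ in these coordinates. Then $t_1$ is a height on $\Sigma_n$. Uniformly on $O'$ we have $\Phi_n\to f$ and $t_1\to0$.

For $x\in O\cap\Sigma_n$, a supporting plane at $F_n(x)$ spans an open round disk disjoint from $Y_n$. Its boundary passes within $t_1(x)$ of $\Phi_n(x)$. Since $Y_n$ becomes dense in the open set $f(O')$, the diameters of these disks tend to $0$ uniformly. By (13), for large $n$ the set $Y_n$ is finite in a fixed neighborhood of $f(\bar O)$.

Thus $F_n(O)$ is covered by the ideal polygons above finitely many small Delaunay cells of $Y_n$. After triangulating these, $t_1$ is polyhedral on $O$ with mesh tending to $0$. Its flat metric is $|d\Phi_n|^2$, and its cone angles are $2\pi$.

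The map $\Phi_n$ is injective on $O$. Indeed, of two points on one vertical line, the lower would lie strictly under the supporting hemisphere at the upper. Lemma 3 now gives, for compact $K\subset O$,
$$\limsup_n\int_Kt_1^2\nu_1^{-1/2}\,dA\le C\operatorname{Area}f(K). \tag{14}$$

**Step 4: conformality.** Shrink $O$ slightly and choose concentric disks $G\Subset G'\Subset G''\Subset O$. By (12) and (14), the number $\Lambda$ in Proposition 4 can be chosen independent of $n$. So can $\varrho>0$: the length element $t_i\,ds$ dominates the flat one, (H1) holds, and $\Phi_n$ converges to an embedding. By (H2) we may take $\sigma\to0$. Letting first $n\to\infty$ and then $L\to\infty$ gives
$$\int_G\|B_1-B_0\|\,d\mu\to0. \tag{15}$$

After a reflection, assume that $f$ preserves orientation, and hence that $\Phi_n$ does for large $n$. Let $m_n$ and $m$ be the Beltrami coefficients of $g_n$ and $\mathfrak c$ in a fixed chart. By (6) and (15),
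$$\partial_{\bar z}\Phi_n-m_n\partial_z\Phi_n\to0\quad\text{in }L^1(G).$$

For measurable $Z\subset G$, Hölder's inequality gives $\int_Zt_0^2\,dA\le\Lambda^{2/3}A_0(Z)^{1/3}$. Therefore $\mu(Z)\le\Lambda^{5/6}A_0(Z)^{1/6}$. By (6) the derivatives $D\Phi_n$ are uniformly integrable. Hence they converge weakly in $L^1$ to $Df$, and $(m_n-m)\partial_z\Phi_n\to0$ in $L^1$.

So $f$ is a $W^{1,1}_{\rm loc}$ homeomorphism with $f_{\bar z}=mf_z$ and $\|m\|_\infty<1$. Its Jacobian is locally integrable, so $f\in W^{1,2}_{\rm loc}$. Thus $f$ is conformal for $\mathfrak c$. ∎

## 5. Convergence of the maps

Suppose now that $Y_n=W_n\cup E_n$, where $E_n$ is a point or a closed round disk and $W_n$ is closed and discrete in its complement. Put $S_n=\hat\Sigma_n\setminus E_n$ and assume $X_n\subset S_n$. Pass to a subsequence with $E_n\to E$. By (13), $f(X)\cap E=\varnothing$, so $E$ is a point or a closed round disk.

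**Lemma 6.** *Let $\eta_n:S_n\to\mathbb R$ be continuous, locally Lipschitz on $\Sigma_n$, and pointwise convergent on $X$ to $\eta$. Assume:*

1. *$\int_{\{a<\eta_n<b\}}|\nabla\eta_n|^2dA\le C(b-a)$ whenever $a+1\le b\le0$;*
2. *for almost every $s<0$, the set $\{\eta_n=s\}$ is a union of arcs in $\Sigma_n$, each leaving every compact subset of $S_n$.*

*If $x_k\in X$ and $\eta(x_k)\to-\infty$, then $\operatorname{dist}(f(x_k),E)\to0$.*

*Proof.* Otherwise infinitely many $f(x_k)$ lie in an open half-space $H$ whose distance from $E_n$ is at least some $c>0$ for large $n$. Choose two of them with $\eta(x_{k'})<a<b<\eta(x_k)<0$ and $b-a$ large.

For large $n$, the connected set $F_n^{-1}(H)\subset S_n$ contains both points, so it meets every level $s\in(a,b)$. For almost every such $s$, the image of that level contains an arc from $H$ to $E_n$. By the coarea formula and (F2),
$$c(b-a)\le\int_{\{a<\eta_n<b\}}|\nabla F_n||\nabla\eta_n|\,dA\le C\sqrt{b-a}.$$
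This is impossible when $b-a$ is large. ∎

For both theorems it suffices to show that every subsequence has a further subsequence along which suitably normalized maps converge to the given uniformization.

### The first limit in Theorem A

Identify the source and target domes by the given isometry. Let $t_0$ be the height of the source dome, and let $Y_n=W_n\cup\mathbb D^c$.

Fix $O\Subset\Omega$. The disks that meet $O$ and avoid $V_n\cup\Omega^c$ have diameters tending to $0$. So for large $n$ the source dome contains a graph over $O$ formed by small Delaunay faces. Vertical projection puts us in the setting of §4, with $X=\Omega$, $g_n=|dz|^2$ and all cone angles $2\pi$. Let $f_\infty$ be a limit given by Proposition 5. It is holomorphic, because the isometries preserve orientation.

Let $x_k\in\Omega$ tend to $q\in\partial\Omega\subset\hat{\mathbb C}$. Choose source coordinates with $q=0$ and another point of $\Omega^c$ at $\infty$. Let $\eta_n$ be the function $\zeta$ on the source dome. It converges on $\Omega$ to $\log|z|$, and condition 1 of Lemma 6 is (F2).

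In the compactified source dome, each level set is a plane section through the interior of a convex body, hence a Jordan curve. It meets $\Omega^c$, which is connected and contains $0$ and $\infty$. All but countably many levels avoid $V_n$. This gives condition 2.

By Lemma 6, $f_\infty:\Omega\to S^2\setminus E$ is proper, hence onto. In particular $E$ is a disk. Compose with a convergent sequence of Möbius maps taking $S^2\setminus E_n$ to $\mathbb D$, and then with a fixed automorphism of $\mathbb D$. We obtain $h_n\in\operatorname{Aut}\mathbb D$ with $h_n\circ f_n\to f$. Evaluating at $p$ gives $h_n(0)\to0$. So $h_n$ differs from a rotation by $o(1)$, uniformly on $\mathbb D$. ∎

### Proof of Theorem B

Let $X=\tilde M$, and let $t_0$ be the lifted height (1). By (H3) the discrete uniformization exists, and it puts us in the setting of §4. If $X$ is a sphere, take $\epsilon_*=1$. Then the limit embedding is onto, and we are done.

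Otherwise let $\Pi:X\to\mathbb K$ uniformize the smooth metric $g$. The model is the same for $g$ and $\mathfrak c$, since the two structures are quasiconformally equivalent. The Euclidean or Poincaré metric of $\mathbb K$ descends to a metric $g_*$ on $M$.

Choose smooth nonzero functions $\psi_j$ with $\sum\psi_j^2=1$, compactly supported in a locally finite family of disks. Take the disks so small that their lifts have $g_*$-diameter at most $1$ and $g/g_*$ varies by at most a factor $2$ on each. Define
$$\epsilon_*(x)=\min\Big\{1,\ \min_{j:\,x\in\operatorname{supp}\psi_j}\frac{\|\psi_j\|_{L^2(g)}}{\|d\psi_j\|_{L^2(g)}}\Big\}.$$
By (H1), (H3) and Lemma 3, every lift of every $\psi_j$ satisfies $\int\psi_j^2t_0^2\,dA\le C\int\psi_j^2\,dA_g$.

Put $\eta=\log|\Pi-q|$ if $\mathbb K=\mathbb D$ and $q\in\partial\mathbb D$. Put $\eta=\log(3/|\Pi|)$ if $\mathbb K=\mathbb C$. On each lifted disk meeting $\{\eta<0\}$, the function $\eta$ varies by at most $1$ and $|d\eta|_g$ varies by a bounded factor. Since $|\nabla\eta|\le\lambda t_0|d\eta|_g$, summing over these disks gives
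$$\int_{\{a<\eta<b\}}|\nabla\eta|^2dA\le C\int_{\{a-1<\eta<b+1\}}|d\eta|_g^2\,dA_g\le C(b-a) \tag{16}$$
for $a+1\le b\le0$.

*The case $\mathbb K=\mathbb D$.* The negative level sets of $\eta$ are crosscuts, so Lemma 6 applies for every $q$. As before, the limit map is onto $S^2\setminus E$. Hence $E$ is a disk, and so is $E_n$ for large $n$.

*The case $\mathbb K=\mathbb C$.* A conformal or anticonformal embedding of $\mathbb C$ omits exactly one point, so the limit map is onto $S^2\setminus E$. It remains to show that each $E_n$ is a point.

Fix $n$. By (16), (F2) and the coarea formula, there are circles $\gamma_k=\{|\Pi|=s_k\}$, with $s_k\to\infty$, whose images under $F_n$ have lengths tending to $0$. They eventually separate any given vertex from $E_n$. If $E_n$ had two points, the chord argument in Step 1 of Proposition 5 would show that $F_n(\gamma_k)$ converges to the image of every vertex. This is absurd.

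In both cases, compose with a convergent sequence of Möbius maps taking $S^2\setminus E_n$ to $\mathbb K$, and then with a fixed conformal or anticonformal automorphism of $\mathbb K$. This gives $f_n\to f$.

A deck transformation $\gamma$ acts on the discrete model by an automorphism $\rho_n(\gamma)$ with $f_n\circ\gamma=\rho_n(\gamma)\circ f_n$. Therefore $\rho_n(\gamma)\to f\gamma f^{-1}$. ∎

## 6. Convergence of the conformal factors

We prove the second limit in Theorem A. Rotations do not change $u_n$, so assume $f_n\to f$. Near any point of $\Omega$, take disks $G\Subset O$ as in Step 4 of Proposition 5, and use the notation of §3. Here $\theta_0=\theta_1=2\pi$, so the right side of (9) is bounded.

**A maximum principle.** *Let $D\Subset G$ be a disk with no vertex on its boundary. Then every vertex $v\in D$ satisfies*
$$\min_{\partial D}w\le u(v)\le\max_{\partial D}w.$$

Put $c=\max_{\partial D}w$, and suppose $U=\{v\in V\cap D:u(v)>c\}$ is nonempty. Let $C_i$ be the union of the $t_i$-cells of the vertices in $U$. Put $N=\{x\in D\cap\Sigma:w(x)>c\}$.

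On the $t_1$-cell of $v\in U$ we have $w\ge u(v)>c$. That cell is connected and approaches $v$, so it lies in $D$. Thus $C_1\subset N$.

Now let $x\in N$ lie in the $t_0$-cell of $v'$. Along the ray to $v'$ in that cell, $\beta_0$ decreases at unit speed, so $w$ is nondecreasing. The ray cannot meet $\partial D$. Hence $v'\in D$ and $u(v')\ge w(x)>c$. Thus $N\subset C_0$.

The set $C_1$ is closed and nonempty, while $N$ is a proper open subset of the connected surface $\Sigma$. So $N\setminus C_1$ has positive area. But Lemma 2 gives $C_0$ and $C_1$ the same area $2\pi|U|$, a contradiction. Exchanging the two heights gives the lower bound.

**Equicontinuity.** Consider an annulus $Z=\{a<|z-x|<b\}$, with $b\ge2a$ and $\{|z-x|\le b\}\subset G$. Use (9), and apply (8) with $\omega=t_0^2$ and (12) on dyadic subannuli. For large $n$,
$$\int_Z\frac{|d\varphi(w)|}{|z-x|}\,dA_0\le\Big(\int_G\hat\delta\,\varphi'(w)\,dA\Big)^{1/2}\Big(\int_Z\frac{|\nabla w|^2\,t_0^2}{\hat\delta\,|z-x|^2}\,dA\Big)^{1/2}\le C\sqrt{\log(b/a)}.$$
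So $\varphi(w)$ has oscillation at most $C/\sqrt{\log(b/a)}$ on some concentric circle avoiding the vertices. By the maximum principle, the same bound holds for $\varphi(u_n)$ on the vertices inside it. Along a subsequence, $u_n$ therefore converges locally uniformly to a continuous function $u:G\to[-\infty,\infty]$, with the extended line metrized by $\varphi$.

The function $\log(t_1/t_0)$ has the same limit. To see this, write $x=\sum a_j\xi_j$ in its $t_0$-face. Lemma 1, applied to its $t_1$-face, gives
$$1/t_1(x)\ge2\sum a_je^{-u_{\xi_j}},\qquad\text{whereas}\qquad 1/t_0(x)=2\sum a_j.$$
So $\log(t_1/t_0)(x)$ is at most the largest value of $u_n$ at the vertices of the $t_0$-face. Symmetrically, it is at least the smallest value at the vertices of the $t_1$-face. Both faces shrink uniformly, the second by (13).

**Identification of the limit.** For a closed disk $D\subset G$ with area $|D|$,
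$$\int_Dt_0^2\nu_0\,dA=|D|,\qquad\int_Dt_1^2\nu_1\,dA=\operatorname{Area}\Phi_n(D)\to\int_D|f'|^2.$$
If $u<-m$ on $D$, then (12) gives $\int_D|f'|^2\le Ce^{-2m}|D|$. If $u>m$ on $D$, then (14) gives $|D|\le Ce^{-2m}\int_D|f'|^2$. Since $f'\ne0$, shrinking $D$ shows that $u$ is finite everywhere.

Thus $t_1/t_0$ is bounded on $D$ for large $n$. Since $|\nu_1-\nu_0|\le\|B_1-B_0\|$, (15) gives $\int_Dt_1^2|\nu_1-\nu_0|\,dA\to0$. Therefore $\int_D|f'|^2=\int_De^{2u}$ for every $D$, and $e^u=|f'|$. The limit does not depend on the subsequence, so Theorem A follows. ∎

## 7. The Corollary, and an example

**Lemma 7.** *Let $(M,g)$ be closed, and consider a sufficiently small geodesic triangle with longest side $l$. It has a $(1+Cl^2)$-bi-Lipschitz map onto the Euclidean triangle with the same side lengths, and this map is isometric on each side. Corresponding angles differ by at most $C$ times the area. The constant depends only on $(M,g)$.*

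*Proof.* Parametrize the shortest side by arclength $s\in[0,a]$. Let $\rho(s)$ be the distance to the opposite vertex, so that $l/2\le\rho\le l$. Define $\vartheta\in(0,\pi)$ by $\rho'=\cos\vartheta$, and put $H=\rho\sin\vartheta$ and $q=\rho^2/2$. Bars denote the corresponding Euclidean quantities.

Distance circles have curvature $k=(1+O(l^2))/\rho$, and $\vartheta'=-k\sin\vartheta$. Hence $(\log H)'=O(l)$, so $H$ is constant up to a bounded factor. Also $q''=1+O(H^2)$, whereas $\bar q''=1$. Since $q=\bar q$ at both endpoints,
$$q-\bar q=O(a^2H^2),\qquad q'-\bar q'=O(aH^2).$$
Using $H^2=2q-q'^2$, we obtain
$$\bar H/H=1+O(al),\qquad\rho/\bar\rho=1+O(a^2H^2/l^2),\qquad(\rho/\bar\rho)'=O(aH^2/l^2).$$

Give coordinates $(\tau,s)$ to the point at fraction $\tau$ along the geodesic from the opposite vertex to $s$. Match points of the two triangles that have equal coordinates. This map is isometric on each side. Polar coordinates give orthonormal coframes
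$$e_1=d(\tau\rho),\quad e_2=(1+O(l^2))\,\tau\sin\vartheta\,ds;\qquad\bar e_1=d(\tau\bar\rho),\quad\bar e_2=\tau\sin\bar\vartheta\,ds.$$
By the estimates above, $e_1=(\rho/\bar\rho)\bar e_1+O(aH)\bar e_2$ and $e_2=(1+O(l^2))\bar e_2$. This proves the bi-Lipschitz bound.

From $\cos\vartheta=q'/\rho$ and $\sin\vartheta=H/\rho$ we get $\vartheta-\bar\vartheta=O(aH)$. The area is comparable to $aH$, so this controls two of the angles. Gauss–Bonnet controls the third. ∎

**Proof of the Corollary.** The center of a Delaunay circumdisk of radius $R$ is at distance $R$ from the vertex set. So the circumradii tend to $0$ whenever the vertices become dense.

In case 1, the maps of Lemma 7 fit together and give (H1), with $\mathfrak c$ the conformal class of $g$. The angle estimate gives $\sum|2\pi-\theta_n|\le C\operatorname{Area}(M)$, so (H2) holds. The given triangulations need not be Delaunay.

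In case 2, the metric and the total absolute curvature are fixed. The metric is bi-Lipschitz equivalent to a smooth one, as one sees by rescaling angles at the cone points.

In case 3, comparing the areas of small balls gives $\max|2\pi-\theta_n|\to0$. With the bound on $|V_n|$, this gives (H2). ∎

**Example.** Tile a flat torus by a $2m\times2m$ grid of rectangles with sides $2$ and $3$. On successive grid lines made of sides of length $2$, set $e^u=2$ and $e^u=1/2$ alternately. Vertex scaling turns each rectangle into an isosceles trapezoid with bases $1$ and $4$, legs $3$, and diagonals $\sqrt{13}$. Each trapezoid contains its circumcenter, so the new tiling is Delaunay. Its discrete uniformization is therefore the original rectangular torus, of aspect ratio $3/2$.

By reflection, the classical conformal structure of the new torus is also rectangular. Its aspect ratio is the extremal distance between the bases of one trapezoid. The trapezoid lies in an annular sector of angle $\pi/3$ and radii $\sqrt3/2$ and $4$, whose radial segments cross both bases. So this ratio is at most
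$$\frac3\pi\log\frac8{\sqrt3}<1.47.$$

After rescaling to area $1$, these tori are uniformly bi-Lipschitz to a fixed flat torus, with $\varepsilon\asymp1/m$ and $\kappa\asymp m^2$. Their discrete and classical conformal structures stay a fixed distance apart. Thus a small mesh alone does not bring the two structures together, even when $\varepsilon^2\kappa$ is bounded.
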